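# Tensor tomography of all orders from analyticity in the velocity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Paternain, Salo and Uhlmann proved that the geodesic ray transform on $m$-tensors is solenoidally injective on a simple $n$-manifold whose terminator value is at least $m(m+n-1)/(2m+n-2)$. This threshold grows like $m/2$. We show that the threshold $2$ suffices for every order and every dimension. The proof shows that the solution of the transport equation is real-analytic in the velocity, although the metric is only smooth, and then uses unique continuation. We also generalize their theorem for Anosov manifolds. In both settings we obtain injectivity for all orders on manifolds with terminator value arbitrarily close to $1$.

## 1. Introduction

Metrics and tensors are smooth and real. We identify a symmetric $m$-tensor $f$ with the function $f_x(v,\dots,v)$ on $TM$. We write $X$ for the geodesic vector field and $R_v=R(\cdot,v)v$. The largest sectional curvature of a plane containing $v$ is $K_{\max}(v)$.

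A compact connected manifold is *simple* if it is nontrapping, has strictly convex boundary and has no conjugate points. It is then diffeomorphic to a closed ball. The transform $I_m$ integrates $f$ over maximal geodesics if $M$ is simple, and over closed geodesics if $M$ is closed and Anosov. It is *s-injective* if $I_mf=0$ implies $f=Xp$ for a symmetric $(m-1)$-tensor $p$ vanishing on $\partial M$.

The *terminator value* $\beta_{\rm Ter}$ is the supremum of those $\beta\ge0$ for which $J''+\beta R_{\dot\gamma}J=0$ has no conjugate points. It is infinite exactly in nonpositive curvature. Put
$$\beta_{m,n}=\frac{m(m+n-1)}{2m+n-2},\qquad n=\dim M.$$

### Previous results

On simple and Anosov surfaces, $I_m$ is s-injective for all $m$ [PSU13, G]. For $n\ge3$ and $m\ge2$ the problem is open. To my knowledge, the best results are the following.

* **Terminator conditions.** Paternain, Salo and Uhlmann [PSU15, Theorems 1.6 and 1.4] proved s-injectivity on simple manifolds with $\beta_{\rm Ter}\ge\beta_{m,n}$ and on Anosov manifolds with $\beta_{\rm Ter}>\beta_{m,n}$. This extends [PeS, CS, D]. If there is any positive curvature, it covers only finitely many $m$.
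* **Convex foliations.** Building on [UV], s-injectivity was proved under a strictly convex foliation condition for $m\le2$ [SUV] and for $m=4$ [DUZ], where higher orders are also discussed. This includes simple manifolds without focal points. Amar [A] and Lam [L] showed that simple manifolds need not have such a foliation.
* **Analytic and generic metrics.** See [SU] for $m=2$ on simple manifolds, and [CL] for generic Anosov metrics.

### New results

Along a unit speed geodesic $\gamma:[0,T]\to M$, use a parallel orthonormal frame to regard $R_{\dot\gamma(t)}$ as a symmetric $n\times n$ matrix $R(t)$. Call $\gamma$ *admissible* if there is a smooth $\sigma(t,b)>0$ on $[0,T]\times(\mathbb R^n\setminus0)$, positively homogeneous of degree one in $b$, such that
$$L\sigma:=\partial_t^2\sigma+(R(t)b)\cdot\partial_b\sigma<0. \tag{1}$$

**Theorem 1.** *Let $(M,g)$ be simple, with $n\ge3$. If every maximal geodesic is admissible, then $I_m$ is s-injective for every $m\ge1$. The hypothesis holds in each of the following cases:*

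*(a) $\beta_{\rm Ter}\ge2$;*

*(b) $M$ has no focal points;*

*(c) on every maximal geodesic, no nontrivial solution of $y''+K_{\max}(\dot\gamma)y=0$ has two zeros.*

For $m,n\ge3$ we have $\beta_{m,n}\ge15/7$. So (a) strictly improves [PSU15, Theorem 1.6] for every $m\ge3$ and removes the dependence on $m$. Case (c) is new also for $m=2$. Section 6 gives manifolds that satisfy (c), admit no strictly convex function, and have $\beta_{\rm Ter}$ arbitrarily close to any prescribed number in $(1,\infty)$.

For closed manifolds, let $\mathcal Z$ be the space of smooth fields $W(x,v)\perp v$ on $SM$, on which $X$ acts by covariant differentiation. Norms and inner products are in $L^2$.

**Theorem 2.** *Let $(M,g)$ be Anosov, $m\ge2$ and $N=\beta_{m,n}-1$. Suppose there are $\varphi\in C^\infty(M)$, $s\in[0,1/\beta_{m,n})$ and $\varepsilon>0$ such that, for all $W\in\mathcal Z$,*
$$\big((R_v+X^2\varphi+\kappa(X\varphi)^2+\varepsilon)W,W\big)\le s\|XW\|^2,\qquad \kappa=\frac{1+sN(N+1)}{(1+sN)(1-s(N+1))}. \tag{2}$$
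*Then $I_m$ is s-injective. In particular, taking $s=0$, all the $I_m$ with $m\geq 2$ are s-injective if some $\varphi$ satisfies*
$$K_{\max}(v)+\nabla^2\varphi(v,v)+d\varphi(v)^2<0\quad\text{on }SM. \tag{3}$$

The case $\varphi=0$ contains [PSU15, Theorem 1.4]. Indeed, Proposition 7.1 and Theorem 7.2 there give $(R_vW,W)\le\beta_{\rm Ter}^{-1}\|XW\|^2$ and $((R_v+\alpha)W,W)\le\|XW\|^2$ with $\alpha>0$. If $\beta_{\rm Ter}>\beta_{m,n}$, a convex combination of these gives (2).

Condition (3) is negativity of Wylie's weighted sectional curvature [W]. It allows $\beta_{\rm Ter}$ to be arbitrarily close to $1$ (Section 6), so the generalization is strict for every $m\geq2$.

I do not prove s-injectivity on all simple or all Anosov manifolds. For $m=2$, and for closed manifolds, the new results enlarge the class of manifolds but do not lower the threshold expressed through $\beta_{\rm Ter}$ alone.

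The proofs draw on several earlier ideas. Weights in the vertical frequency were used in negative curvature by Paternain and Salo [PS]. Section 4 uses Hörmander's commutator method and is in the spirit of unique continuation under partial analyticity [T]. The use of two Riccati solutions in case (b) adapts an idea for surfaces from [ShU].

## 2. Construction of the weight

**Lemma 3.** *Each of (a), (b), (c) implies that every maximal geodesic is admissible.*

*Proof.* Fix a geodesic, and choose $\mu>0$ so small that $h_0(t)=\cos(\sqrt\mu\,t)$ is positive on $[0,T]$.

*Cases (a) and (b).* We first show that every symmetric matrix function $B$ vanishing at $0$ and $T$ satisfies
$$\int_0^T\big(|B'|^2-2\operatorname{tr}(BRB)\big)\,dt\ge0, \tag{4}$$
where $|\cdot|$ is the Hilbert–Schmidt norm.

Absence of $\beta$-conjugate points gives the index inequality $\beta\int\langle RW,W\rangle\le\int|W'|^2$ for fields vanishing at the endpoints. In case (a) this inequality therefore holds with $\beta=2$. Apply it to the columns of $B$.

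In case (b), the Jacobi fields vanishing at $0$, respectively at $T$, give symmetric solutions $U_+\ge0$ and $U_-\le0$ of $U'+U^2+R=0$ on $(0,T)$. For $B$ compactly supported in $(0,T)$, integration by parts shows that the left side of (4) equals
$$\int_0^T\big(|B'-U_+B-BU_-|^2-2\operatorname{tr}(BU_+BU_-)\big)\,dt.$$
This is nonnegative since $BU_+B\ge0\ge U_-$. Density gives (4).

By (4), for $0\le s\le1$ the problem
$$-B''-s(RB+BR)+\mu B=I,\qquad B(0)=B(T)=I$$
is coercive on symmetric matrices. It has a unique smooth solution $B_s$, continuous in $s$, and $B_0$ is positive definite.

If positivity fails at a first value of $s$, then $B_s\ge0$ everywhere and $B_s(t_0)b=0$ for some interior $t_0$ and some $b\ne0$. Hence $\langle B_s''(t_0)b,b\rangle\ge0$. But the equation gives $\langle B_s''(t_0)b,b\rangle=-|b|^2$. So $B_1$ is positive definite.

Set $Q=\langle B_1b,b\rangle$ and $\sigma=\sqrt{h_0Q}$. Since $LQ=\mu Q-|b|^2$,
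$$\frac{2L\sigma}{\sigma}=\frac{h_0''}{h_0}+\frac{LQ}{Q}-\frac12\Big(\frac{h_0'}{h_0}-\frac{Q'}{Q}\Big)^2\le-\frac{|b|^2}{Q}<0.$$

*Case (c).* Write $K=K_{\max}(\dot\gamma)$. Disconjugacy on a compact interval persists when $K$ is increased slightly, and it implies the existence of a positive solution. After smoothing we obtain $h>0$ with $h''+Kh<0$. Write $b=b_0\dot\gamma+b_\perp$ and put
$$\sigma=h\sqrt{|b_\perp|^2+\epsilon^2b_0^2}+h_0\sqrt{b_0^2+\epsilon^2|b_\perp|^2}.$$
Since $R\dot\gamma=0$ and $\langle Rb,b\rangle\le K|b_\perp|^2$,
$$L\sigma\le(h''+Kh)|b_\perp|+h_0''|b_0|+O(\epsilon)|b|.$$
This is negative for small $\epsilon$. ∎

Let
$$\mathcal N=\{(x,v,b):v,b\in T_xM,\ |v|=|b|=1\},$$
with its natural measure. Lift $X$ by transporting $b$ parallelly, so that $L=X^2+(R_vb)\cdot\partial_b$.

**Lemma 4.** *Suppose all maximal geodesics of the simple manifold $M$ are admissible. Then there is a smooth positive $\sigma(x,v,b)$, defined for $|v|=1$ and $b\ne0$ and homogeneous of degree one in $b$, with $L\sigma\le-q\sigma$ for a constant $q>0$. We may arrange that on each sphere $|b|=1$ the function $1/\sigma$ is a polynomial in $b$ of degree at most a fixed integer $d$.*

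*Proof.* Add a thin collar to obtain a nontrapping manifold $M_1$ with strictly convex boundary, in which geodesics leaving $M$ do not return. The exit map $\pi:SM\to\partial SM_1$ is smooth, and its fibres are the maximal orbits in $SM$.

On each orbit take a function satisfying (1). For a one-point orbit tangent to $\partial M$, use $(1-Ct^2)|b|$ with $C$ large. Extend the function slightly along the orbit, and then to a neighbourhood. Since $L$ differentiates only along the orbit and in $b$, the inequalities $\sigma>0$ and $L\sigma<0$ hold near the orbit. By compactness they hold over $\pi^{-1}(O)$, for a neighbourhood $O$ of its exit point.

The operator $L$ is linear and commutes with multiplication by functions $\chi\circ\pi$. A partition of unity of this form therefore gives a global $\sigma$.

Finally, $L\sigma<0$ is a $C^2(\mathcal N)$-open condition. So we may replace $1/\sigma$ on $\mathcal N$ by a long partial sum of its spherical harmonic expansion in $b$. ∎

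## 3. Analyticity in the velocity

Let $M$ be simple and $I_mf=0$. By the regularity theorem for the transport equation, there is $u\in C^\infty(SM)$ with $Xu=f$ and $u|_{\partial SM}=0$ ([PSU12, Proposition 5.2]; [PSU23, Chapter 5]). Extend $u$ to be positively homogeneous of degree $m-1$. Then
$$u\in C^\infty(TM\setminus0),\qquad Xu=f,\qquad u=0\text{ over }\partial M. \tag{5}$$
We must show that $u$ is a polynomial on each fibre. Identify $M$ with a closed ball in $\mathbb R^n$, so that $TM=M\times\mathbb R^n$.

**Proposition 5.** *If all maximal geodesics are admissible, then $v\mapsto u(\cdot,v)$ is a real-analytic map $\mathbb R^n\setminus0\to L^2(M)$.*

*Proof.* All constants are independent of the integer $k$. Norms and integrals are over $\mathcal N$ unless indicated.

**Step 1: the differentiated equation.** On $TM\oplus TM$, let $X$ and $H$ be the horizontal lifts of $v$ and $b$ for the Levi-Civita connection, and let $D=b\cdot\partial_v$. Then
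$$[D,X]=H,\qquad[D,H]=0,\qquad[X,H]=r\cdot\partial_v+r'\cdot\partial_b,$$
where $r=R(b,v)v\perp v$ and $r'=R(b,v)b\perp b$.

The function $u_k=D^ku$ is homogeneous of degree $m-1-k$ in $v$, and is a homogeneous polynomial of degree $k$ in $b$. For $k>m$,
$$Xu_k+kHu_{k-1}=0,\qquad\partial_bu_k=k\,\partial_vu_{k-1}. \tag{6}$$

Put $c=\langle v,b\rangle$ and $V=(b-cv)\cdot\partial_v$. The fields $X,H,V$ are tangent to $\mathcal N$. On $\mathcal N$ we have
$$Xc=0,\qquad[V,X]=H-cX,\qquad[V,H]=0,\qquad u_k=Vu_{k-1}+(m-k)c\,u_{k-1}.$$

Take $\sigma$ from Lemma 4 and define
$$\rho=\log\sigma,\qquad\nu=V\rho-c,\qquad Y=H+(X\rho)V+\nu X,$$
$$z=z_k=\sigma^{-k}u_k,\qquad w=\sigma^{-k}u_{k-1}=\sigma^{-1}z_{k-1}.$$
Then
$$z=Vw+(k\nu+mc)w,\qquad Xz+k(X\rho)z+kHw+k^2(H\rho)w=0. \tag{7}$$
Substituting the first equation into the second gives
$$XVw+kYw+mc\,Xw+g_kw=0, \tag{8}$$
where $g_k=kX\nu+k(X\rho)(k\nu+mc)+k^2H\rho$. In particular $\|g_k\|_{C^1}\le Ck^2$.

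**Step 2: an energy identity.** Set
$$A=\|Xw\|+k\|w\|,\qquad B=\|Yw\|+\|z\|,\qquad\mathcal E=(A+\|Yw\|)(A+B)+k^{-1}\|z\|^2.$$
By (7) and the definition of $Y$,
$$\|Vw-z\|\le CA,\qquad\|Vw\|+\|Hw\|\le C(A+B). \tag{9}$$

Multiply (8) by $2Yw$ and integrate. The third term contributes $O(\mathcal E)$. Since $w=0$ on $\partial\mathcal N$, the fourth contributes $\int g_kY(w^2)=O(k^2\|w\|^2)=O(\mathcal E)$. For the first, use the pointwise identity
$$\begin{aligned}2(XVw)(Yw)={}&X(Vw\,Yw)+V(Xw\,Yw)-Y(Xw\,Vw)\\&+([X,V]w)\,Yw-Xw\,[V,Y]w-Vw\,[X,Y]w.\end{aligned}$$

The first three terms give no boundary contribution, because $Vw=0$ on $\partial\mathcal N$ and $V$ is tangent to $\partial\mathcal N$. The resulting divergence terms each contain a factor $Xw$ or $Yw$, so they are $O(\mathcal E)$. The next two terms are also $O(\mathcal E)$, since $[X,V]$ and $[V,Y]$ are smooth combinations of $X,H,V$.

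For the last term,
$$[X,Y]=[X,H]+(X^2\rho)V-(X\rho)(H-cX)+(X\nu)X.$$
Modulo smooth multiples of $X$ and $Y$, this is $[X,H]+(X^2\rho+(X\rho)^2)V$. Therefore
$$2k\|Yw\|^2-\int\frac{X^2\sigma}{\sigma}z^2-\int Vw\,[X,H]w=O(\mathcal E). \tag{10}$$

**Step 3: the curvature term.** On each $b$-sphere, $w$ and $z$ are polynomials of degree at most $(d+1)k$. By the eigenvalue formula for spherical harmonics, their gradients along these spheres have norms at most $Ck\|w\|$ and $Ck\|z\|$. In particular $\|r'\cdot\partial_bw\|\le CA$.

The second identity in (6) gives
$$r\cdot\partial_vw=k^{-1}r\cdot\partial_bz+(r\cdot\partial_b\rho)z-k(r\cdot\partial_v\rho)w.$$
As $z$ is homogeneous of degree zero in $b$, we have $r\cdot\partial_bz=Sz$, where $S=(r-\langle r,b\rangle b)\cdot\partial_b$ is tangent to the $b$-spheres. Thus $\|Sz\|\le Ck\|z\|$, and integration by parts gives $\int z\,Sz=O(\|z\|^2)$. Using (9), we obtain
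$$\int Vw\,[X,H]w=\int\frac{r\cdot\partial_b\sigma}{\sigma}z^2+O(\mathcal E).$$

Since $L\sigma\le-q\sigma$, equation (10) yields
$$2k\|Yw\|^2+q\|z\|^2\le C\mathcal E\le C'(A^2+\|Yw\|^2)+\Big(\frac q2+\frac Ck\Big)\|z\|^2.$$
Hence $B\le CA$ for all large $k$.

**Step 4: iteration.** Put $a_k=\|z_k\|+k^{-1}\|Xz_k\|$. By (7), (9) and $w=\sigma^{-1}z_{k-1}$, for large $k$,
$$a_k\le C(A+B)\le C'A\le C''k\,a_{k-1}.$$
It follows that $\|u_k\|\le C^{k+1}k!$ for all $k$.

Let $\mathcal A\Subset\mathbb R^n\setminus0$ be an annulus. By homogeneity, the same bound holds in $L^2(M\times\mathcal A\times[-1,1]^n)$, with a larger $C$. The coefficients of a polynomial of degree $k$ are bounded by $C^{k+1}$ times its $L^2$ norm on the cube, as one sees by expanding in Legendre polynomials. Since $u_k=\sum_{|\alpha|=k}\frac{k!}{\alpha!}b^\alpha\partial_v^\alpha u$, we get
$$\|\partial_v^\alpha u\|_{L^2(M\times\mathcal A)}\le C^{|\alpha|+1}\alpha!.$$
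Sobolev embedding in $v$ gives bounds of the same form for $\|\partial_v^\alpha u(\cdot,v)\|_{L^2(M)}$, locally uniformly in $v$. This is analyticity. ∎

## 4. Unique continuation

This section uses no assumption on curvature, convexity or conjugate points.

**Proposition 6.** *Let $g$ be any smooth metric on a closed ball $M\subset\mathbb R^n$, with $n\ge3$. Let $u$ be positively homogeneous of degree $m-1$ and satisfy (5) for an $m$-tensor $f$. If $v\mapsto u(\cdot,v)\in L^2(M)$ is real-analytic, then $u$ is a polynomial in $v$.*

Extend $g$ smoothly to $\mathbb R^n$. On $\mathbb R^n\times\mathbb C^n$ define
$$Z=\zeta^j\partial_{x^j}-\Gamma^i_{jk}(x)\zeta^j\zeta^k\partial_{\zeta^i},$$
where the $\partial_{\zeta^i}$ are holomorphic derivatives. Write $\|U\|_{\tau,\Omega}=\|e^{\tau x^1}U\|_{L^2(\mathbb R^n\times\Omega)}$.

**Lemma 7 (Carleman estimate).** *Let $\Omega'\Subset\Omega$ be bounded open subsets of $\mathbb C^n$. There are $C,\epsilon,\tau_0>0$ with the following property. Suppose $U$ and $ZU$ are in $L^2(\mathbb R^n\times\Omega)$, $U$ is holomorphic in $\zeta$, and $U=0$ for $x\notin M$. Then for $\tau\ge\tau_0$,*
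$$\sqrt\tau\,\|U\|_{\tau,\Omega'}\le C\|ZU\|_{\tau,\Omega}+Ce^{-\epsilon\tau}\|U\|_{\tau,\Omega}.$$

*Proof.* Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\overline{\Omega'}$. Choose a smooth $\psi(\zeta)\ge0$ equal to $0$ on $\Omega'$ and to $1$ on $\operatorname{supp}d\chi$.

By Cauchy's estimates, $\partial_\zeta U$ is in $L^2(\mathbb R^n\times\operatorname{supp}\chi)$, and hence so is $\zeta\cdot\partial_xU$. Mollification in $x$ therefore approximates both $U$ and $\chi ZU$ in $L^2$. As only $\chi ZU$ is used below, we may assume that $U$ is smooth and supported over a fixed compact set. Constants will be independent of $\tau$ and $\epsilon$.

Consider the vector field
$$\Lambda=Z+\partial_{\bar\zeta^1}.$$
Since $U$ is holomorphic, $\Lambda U=ZU$. The added term makes $x^1$ convex in the following sense:
$$\bar\Lambda\Lambda x^j=\Lambda\bar\Lambda x^j=\delta^{j1}. \tag{11}$$
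In particular, $[\Lambda,\bar\Lambda]$ contains no $x$-derivatives.

Put $\Phi=\tau(x^1-\epsilon\psi)$, $P=\Lambda-\Lambda\Phi$ and $w=e^\Phi\chi U$. For Lebesgue measure, $P^*=-\bar\Lambda-\bar\Lambda\Phi-\overline{\operatorname{div}\Lambda}$. So
$$[P^*,P]=[\Lambda,\bar\Lambda]+(\Lambda\bar\Lambda\Phi+\bar\Lambda\Lambda\Phi)+\Lambda\big(\overline{\operatorname{div}\Lambda}\big).$$
By (11),
$$\|Pw\|^2\ge([P^*,P]w,w)\ge(2\tau-C\epsilon\tau-C)\|w\|^2-C\|\nabla_{\zeta,\bar\zeta}w\|\,\|w\|.$$

For compactly supported functions, $\|\partial_{\zeta^j}w\|=\|\partial_{\bar\zeta^j}w\|$. Holomorphy of $U$ then gives
$$\|\nabla_{\zeta,\bar\zeta}w\|\le C\epsilon\tau\|w\|+Ce^{-\epsilon\tau}\|U\|_{\tau,\Omega}.$$
Also $Pw=e^\Phi(\chi ZU+(\Lambda\chi)U)$, so
$$\|Pw\|\le\|\chi ZU\|_{\tau,\Omega}+Ce^{-\epsilon\tau}\|U\|_{\tau,\Omega}.$$
Fix $\epsilon$ small and take $\tau$ large. The result follows because $\|w\|\ge\|U\|_{\tau,\Omega'}$. ∎

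Let $\mathcal P_j$ be the space of homogeneous polynomials of degree $j$ on $\mathbb C^n$, with any norm. For a function $W$ defined near the real unit sphere $S^{n-1}$, let $\Pi W\in\mathcal P_{m-1}$ be its $L^2(S^{n-1})$-orthogonal projection.

**Lemma 8 (division).** *Let $n\ge3$, and let $\Omega\subset\mathbb C^n$ be a bounded connected open neighbourhood of $S^{n-1}$. There is $C$ such that*
$$|F|\le C\|(\alpha\cdot\zeta)W-F\|_{L^2(\Omega)}$$
*for all $\alpha\in\mathbb C^n\setminus0$, all $F\in\mathcal P_m$, and all holomorphic $W$ on $\Omega$ with $\Pi W=0$.*

*Proof.* Rescaling $W$, we may assume $|\alpha|=1$. If the claim fails, there are $\alpha_j\to\alpha$, $F_j\to F$ with $|F|=1$, and $W_j$ with $\Pi W_j=0$, such that $(\alpha_j\cdot\zeta)W_j\to F$ locally uniformly.

Given $\zeta_0\in\Omega$, choose a small complex disc centred at $\zeta_0$ whose boundary avoids the hyperplane $\alpha\cdot\zeta=0$. The maximum principle on nearby parallel discs bounds $W_j$ near $\zeta_0$. So a subsequence converges locally uniformly to some $W$ with $(\alpha\cdot\zeta)W=F$ and $\Pi W=0$.

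Since $n\ge3$, some real unit vector is orthogonal to both $\operatorname{Re}\alpha$ and $\operatorname{Im}\alpha$. Thus the hyperplane meets $\Omega$. The polynomial $F$ vanishes on a nonempty open subset of the hyperplane, hence on all of it. So $F=(\alpha\cdot\zeta)p$ with $p\in\mathcal P_{m-1}$. Then $W=p$, and $\Pi W=0$ forces $p=0$. This contradicts $|F|=1$. ∎

*Proof of Proposition 6.* Applying $\Pi$ in each fibre gives a smooth $(m-1)$-tensor $\Pi u$ vanishing on $\partial M$. Replace $u$ by $u-\Pi u$ and $f$ by $f-X\Pi u$. We now have $\Pi u=0$, and we show that $u=0$.

Extend $u$ and $f$ by zero outside $M$. The equation $Xu=f$ still holds in distributions, because $u$ vanishes over $\partial M$.

Let $\Omega_j=\{\zeta:\operatorname{dist}(\zeta,S^{n-1})<j\delta\}$ for $j=1,2,3$. For small $\delta$, the function $u$ extends to a bounded holomorphic map $U:\Omega_3\to L^2(\mathbb R^n)$. By analytic continuation $ZU=F$, where $F(x,\cdot)\in\mathcal P_m$ is the complexification of $f$. Thus
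$$\zeta\cdot\partial_xU-F=\Gamma^i_{jk}\zeta^j\zeta^k\partial_{\zeta^i}U.$$

Multiply by $e^{\tau x^1}$ and take the Fourier transform in $x$. For each frequency $\xi$, apply Lemma 8 on $\Omega_1$ with $\alpha=i\xi-\tau e_1$. Plancherel's theorem and Cauchy's estimates give
$$\|F\|_{\tau,\Omega_3}\le C\|\partial_\zeta U\|_{\tau,\Omega_1}\le C'\|U\|_{\tau,\Omega_2},$$
with constants independent of $\tau$.

Insert this in Lemma 7 for $\Omega_2\Subset\Omega_3$. For large $\tau$ the source term is absorbed, leaving
$$\|U\|_{\tau,\Omega_2}\le Ce^{-\epsilon\tau}\|U\|_{\tau,\Omega_3}.$$

Suppose $U\ne0$, and let $t$ be the supremum of $x^1$ on its support. The right side is $O(e^{(t-\epsilon)\tau})$. Letting $\tau\to\infty$ shows that $U=0$ on $\{x^1>t-\epsilon\}\times\Omega_2$. By holomorphy the same holds with $\Omega_3$ in place of $\Omega_2$. This contradicts the definition of $t$. ∎

**Proof of Theorem 1.** By Propositions 5 and 6, the solution $u$ of (5) is a smooth symmetric $(m-1)$-tensor. It vanishes on $\partial M$ and satisfies $Xu=f$. Lemma 3 gives cases (a)–(c). ∎

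## 5. Proof of Theorem 2

In this section, $\nabla^v$ is the vertical gradient on $SM$, and $u_k$ is the component of $u$ of spherical harmonic degree $k$. Let $\theta$ denote multiplication by $X\varphi$, so that $\theta=[X,\varphi]$. Every $D$ in the real span of $X$ and $\theta$ splits as $D_++D_-$, where $D_\pm$ changes the degree by $\pm1$.

**Two quadratic forms.** For real smooth $u$, define quadratic forms in $D$ by
$$G_u(D)=\|D\nabla^vu\|^2,\qquad E_u(D)=G_u(D)-\|\nabla^vDu\|^2+(n-1)\|Du\|^2.$$
The Pestov identity [PSU15, Proposition 2.2] states that
$$E_u(X)=(R_v\nabla^vu,\nabla^vu).$$
Applying it to $e^{it\varphi}u$ and comparing coefficients of $t^2$ gives $E_u(\theta)=0$.

By [PSU15, Lemmas 2.1 and 4.4],
$$D\nabla^vu=\sum_{j\ge1}\nabla^v\Big(\frac{j+n-1}{j+n-2}A_j+\frac{j-1}{j}B_j\Big)+Z_u(D),$$
where $A_j=D_-u_{j+1}$, $B_j=D_+u_{j-1}$, and $Z_u(D)$ is orthogonal to all vertical gradients. Those lemmas give the case $D=X$, and the case $D=\theta$ follows by commuting with $\varphi$.

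Put $P_j=\beta_{j,n}$, $Q_j=P_j-1$ and $e_j=(2j+n-2)^2/(j(j+n-2))$. The vertical Laplacian has eigenvalue $j(j+n-2)$ in degree $j$. So when $u_0=u_1=0$,
$$\begin{aligned}G_u(D)&=\|Z_u(D)\|^2+\sum_je_j\|P_jA_j+Q_jB_j\|^2,\\E_u(D)&=\|Z_u(D)\|^2+\sum_je_j\big(P_j\|A_j\|^2-Q_j\|B_j\|^2\big).\end{aligned} \tag{12}$$

**Reduction.** Suppose $I_mf=0$. The smooth Livšic theorem [LMM] gives a smooth solution of $Xa=f$. We may take $a$ of parity $(-1)^{m+1}$ in $v$. Put
$$\mu=\frac N{1+sN},\qquad u=e^{-\mu\varphi}\sum_{k\ge m+1}a_k.$$
Then $(X+\mu\theta)u$ has no components of degree greater than $m$. It suffices to show that $u=0$.

**Averaging.** For $j=m,m+2,\dots$, set $x_j=P_j+N$ and $y_j=Q_j-N$. Since $P_j$ is strictly increasing, $y_m=0$ and $y_j>0$ for $j>m$. Also
$$x_j-y_j=2N+1,\qquad x_jy_j=P_jQ_j-N(N+1).$$
Define positive numbers $C_k$ and $\omega_j$ recursively by $C_{m+1}=1$ and
$$C_{j+1}=\omega_jx_j/P_j\quad(j\ge m),\qquad C_{j-1}=\omega_jy_j/Q_j\quad(j>m).$$
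Then $C_{j+1}/C_{j-1}=1+O(1/j)$, so $C_k$ grows at most polynomially.

Choose random numbers $c_k=\pm\sqrt{C_k}$, with $c_{m+1}=1$, such that the signs of $c_{j-1}c_{j+1}$ are independent with means $\sqrt{x_jy_j/(P_jQ_j)}\in[0,1]$. Thus
$$\mathbb E(c_{j-1}c_{j+1})=\omega_jx_jy_j/(P_jQ_j).$$
The functions $u^c=\sum c_ku_k$ form a bounded set in $C^\infty(SM)$. Put $G=\mathbb EG_{u^c}$ and $E=\mathbb EE_{u^c}$.

With $A_j,B_j$ formed from $u$, define three nonnegative quadratic forms:
$$S_0(D)=\mathbb E\|Z_{u^c}(D)\|^2,$$
$$S_1(D)=\sum_j\frac{e_j\omega_j}{2N+1}\|x_jA_j+y_jB_j\|^2,\qquad S_2(D)=\sum_j\frac{e_j\omega_jx_jy_j}{2N+1}\|A_j+B_j\|^2.$$
Average (12) and compare the coefficients of $\|A_j\|^2$, $(A_j,B_j)$ and $\|B_j\|^2$, noting that $B_m=0$. This gives
$$G=S_0+(N+1)S_1+NS_2,\qquad E=S_0+S_1-S_2. \tag{13}$$
For $D=X+\mu\theta$ we have $A_j+B_j=0$ when $j>m$. Since $y_m=0$, it follows that $S_2(X+\mu\theta)=0$.

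**Conclusion.** We write $G(\cdot,\cdot)$ and $S_0(\cdot,\cdot)$ for the associated bilinear forms. Apply (2) to $W=\nabla^vu^c$, use $((X^2\varphi)W,W)=-2(XW,\theta W)$, and average. Adding $\nu E(\theta)=0$, where $\nu=N(\kappa+\mu)$, gives
$$E(X)-sG(X)-2G(X,\theta)+\kappa G(\theta)+\nu E(\theta)\le-\varepsilon\,\mathbb E\|\nabla^vu^c\|^2. \tag{14}$$

Let $t=1-s(N+1)>0$. The definition of $\kappa$ gives $(N+1)\kappa+\nu=(N+1)^2/t$. By (13), the left side of (14) equals
$$\big[(1-s)S_0(X)-2S_0(X,\theta)+(\kappa+\nu)S_0(\theta)\big]+tS_1\Big(X-\frac{N+1}t\theta\Big)-(1+sN)S_2(X+\mu\theta).$$
The bracket is nonnegative because $(1-s)\kappa\ge1$. The second term is nonnegative and the third vanishes. Hence $\sum C_k\|\nabla^vu_k\|^2=0$, and $u=0$. ∎

## 6. Examples

These examples are not used in the proofs. They show that the new hypotheses reach beyond the terminator and convexity conditions recalled in Section 1.

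### 6.1. Simple manifolds without strictly convex functions

The first such manifolds are in [A, L]. We give a construction for which (c) can be checked.

Let $n\ge3$, let $r$ be the distance from a pole in the unit sphere $(S^n,g_0)$, and fix $0<r_0<\pi/2$. Put $\Sigma=\{r=r_0\}$ and $\ell=\sqrt{40\tan r_0}$. We choose $\epsilon$ small and then let $\delta\to0$. Constants $C$ do not depend on $\epsilon$ or $\delta$.

*A graph.* Take a maximal $\epsilon\delta$-separated set in $\Sigma$. Move its points one at a time, by at most $\epsilon\delta/4$, so that no three points in a ball of radius $4\ell\delta$ lie within $\eta\delta$ of one great circle of $\Sigma$. This is possible with $\eta=\eta(\epsilon)>0$, since each point has to avoid only boundedly many thin tubes.

Join all pairs at distance at most $5\epsilon\delta$ by great circle arcs, obtaining a graph $\mathcal G$. The vertices are $\frac54\epsilon\delta$-dense. So at each vertex, every covector is nonnegative on some outgoing edge.

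For small $\eta'=\eta'(\epsilon)$, every great circle arc of length at most $2\ell\delta$ meets the $\eta'\delta$-neighbourhood of $\mathcal G$ in length at most $6\epsilon\delta$. Indeed, it comes near only boundedly many edges. If it stays near an edge for length $\sqrt{\eta'}\,\delta$, then its great circle passes within $\eta\delta$ of both endpoints. This can happen for at most one edge.

*The metric.* Let $\psi:\Sigma\to[0,1]$ equal $1$ near $\mathcal G$, be supported within $\eta'\delta/2$ of it, and satisfy $|\nabla^j\psi|\le C(\eta'\delta)^{-j}$ for $j\le2$. Extend it independently of $r$. Fix $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$. Set
$$M=\{r\le r_0+2\delta^2\},\qquad g=e^{2\phi}g_0,\qquad\phi=-(r-r_0)\cot r_0\;\chi\Big(\frac{r-r_0}{\delta^2}\Big)\psi.$$
The boundary is strictly convex. Near $\mathcal G$, the hypersurface $\Sigma$ is totally geodesic with unchanged induced metric, so the edges are $g$-geodesics. A strictly convex function could attain its maximum over $\mathcal G$ neither inside an edge nor at a vertex. So no such function exists, even near $\mathcal G$.

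*Geodesics.* For small $\delta$ we have $|\phi|\le C\delta^2$, $|\nabla\phi|\le C$ and $|\nabla^2\phi|\le C\delta^{-2}$. Parametrize $g$-geodesics by $g_0$-arclength. They have bounded acceleration.

A segment of length at most $\ell\delta$ in the collar $|r-r_0|\le2\delta^2$ spends time at most $C\epsilon\delta$ in $\operatorname{supp}\phi$. This is trivial if its length is at most $\epsilon\delta$. Otherwise $r'=o(1)$ along it, and its projection to $\Sigma$ is $O(\delta^2)$-close to a great circle arc traversed with speed $1+o(1)$.

In the latter case $r''=\cot r_0+o(1)$ off $\operatorname{supp}\phi$, and $r''\ge-C$ on it. A segment of length $\ell\delta$ in the collar would therefore satisfy
$$r(0)-2r(\ell\delta/2)+r(\ell\delta)\ge(10-C\epsilon-o(1))\delta^2>8\delta^2,$$
which is impossible. Moreover, a geodesic entering the collar from inside reaches $r=r_0-\delta^2$ with $r'\ge\delta/C$. Afterwards $r'$ drops by at most $C\epsilon\delta$, so the geodesic exits $M$.

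Thus each maximal geodesic has length at most $2r_0+o(1)$. Its curvature equals $1$, except on a set of measure at most $C\epsilon\delta$ within $C\delta$ of its endpoints, where it is at most $C\delta^{-2}$. For $y$ vanishing at the endpoints, $y^2\le C\delta\int y'^2$ on that set. Hence, in $g$-arclength,
$$\int K_{\max}\,y^2\le\Big(\frac{4r_0^2}{\pi^2}+C\epsilon+o(1)\Big)\int y'^2.$$
So $M$ is simple and satisfies (c). This inequality bounds $\beta_{\rm Ter}$ from below, and the unperturbed inner cap bounds it from above. Consequently $\beta_{\rm Ter}$ is as close as we wish to $(\pi/2r_0)^2$, which is an arbitrary number in $(1,\infty)$.

### 6.2. Anosov manifolds with terminator value close to 1

We use the conformal duality of [W]. Let $(M,g_0)$ be a closed hyperbolic manifold containing an embedded ball of radius $r_1+2$. Finite covers provide these for every $r_1$. Let $r$ be the distance from the centre of the ball.

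Choose a smooth concave nondecreasing $\chi$ with $\chi(t)=t+\epsilon$ for $t\le\cosh r_1$, and constant for $t\ge\cosh(r_1+1)$. Put $h=\chi(\cosh r)$, extended as a constant. Since $\nabla^2_{g_0}\cosh r=(\cosh r)g_0$ and $t\chi'(t)<\chi(t)$, we have $\nabla^2_{g_0}h<hg_0$.

Set $g=h^{-2}g_0$ and $\varphi=-\log h$. For $g$-orthonormal $v,e$, the conformal change formulas give
$$K_g(v,e)+\nabla_g^2\varphi(v,v)+d\varphi(v)^2=h^{-1}\nabla^2_{g_0}h(e,e)-g_0(e,e)<0.$$
So (3) holds.

By (3), the positive function $y=e^\varphi$ satisfies $y''+K_{\max}y<0$ along every geodesic. This excludes conjugate points, and it persists under $C^2$-small changes of $g$. By Ruggiero's theorem [R], the $C^2$-interior of the set of metrics without conjugate points consists of Anosov metrics. Theorem 2 therefore applies for every $m\geq2$.

As $\epsilon\to0$, the metric on $\{r\le r_1\}$ converges smoothly to a cap of the unit sphere of radius $\arctan(\sinh r_1)$. This radius tends to $\pi/2$ as $r_1\to\infty$. So $\beta_{\rm Ter}$ can be made arbitrarily close to $1$, and in particular smaller than $\beta_{m,n}$ for every $m\ge2$.
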